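\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]

\newcommand{\pd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp Gevrey ill-posedness of the Prandtl equations]
{Sharp Gevrey ill-posedness of the Prandtl equations in three and two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q35, 35R25, 76D10}
\keywords{Prandtl equations, ill-posedness, Gevrey class, non-existence, norm inflation, shear flow}

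\begin{abstract}
We prove that the nonlinear Prandtl equations are ill-posed in every Gevrey class of index $s>2$. Arbitrarily close to any shear flow satisfying the instability criterion of Liu, Wang and Yang, there are Gevrey-$s$ data which have no Gevrey-$s$ solution, however small the radius and the lifespan. Thus the index $2$ in the known existence theory is sharp. We also prove non-existence in Sobolev spaces, and norm inflation from every Gevrey class $s>2$ to $H^2$. For the linearized equations we determine the exact growth rate at high frequency and show that the growth lasts for a time independent of the frequency. The results also hold in two space dimensions, near any shear flow with a non-degenerate critical point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At small viscosity, an incompressible flow adjusts to the no-slip condition inside a thin layer along the wall. The Prandtl equations describe this layer to leading order. They have no tangential diffusion, and the normal velocity costs one tangential derivative. The amount of tangential regularity needed to solve them is therefore a basic question of boundary layer theory.

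In two space dimensions, Sobolev regularity is enough for monotonic data, by the work of Oleinik \cite{OS}; see \cite{AWXY,MW} for proofs by energy methods. In three dimensions, a result of this kind holds for flows whose tangential direction does not depend on the distance to the wall \cite{LWY2}. Without structural conditions, local solutions were first obtained for analytic data \cite{SC}. After the work \cite{GM} in the Gevrey class $7/4$, existence and uniqueness for general data in the Gevrey class $2$ were proved by Dietert and G\'erard-Varet \cite{DG} in two dimensions, and by Li, Masmoudi and Yang \cite{LMY} in three.

On the side of instability, G\'erard-Varet and Dormy \cite{GD} showed that a non-degenerate critical point of a two dimensional shear flow creates approximate solutions of the linearized equations which grow like $e^{c\sqrt k\,t}$ at tangential frequency $k$. They deduced linear ill-posedness in Sobolev spaces. Liu, Wang and Yang \cite{LWY} found the same instability in three dimensions, even for monotonic flows, as soon as the initial profile $U_0:\R^+\to\R^2$ satisfies
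\begin{equation}\label{twist}
\det\big(U_0'(z_0),U_0''(z_0)\big)\neq0\quad\text{for some }z_0>0 .
\end{equation}
Profiles with slower decay were treated in \cite{LY}. For the nonlinear equations, the conclusion reached in \cite{GN,GuN,LWY} is that solutions cannot depend on the data in a Lipschitz way.

These results suggest that the index $2$ is optimal, but they do not prove it. As De Anna, Kortum and Scrobogna point out \cite{DKS}, the approximate solutions are compared with exact ones only up to times of order $k^{-1/2}\log k$. The strongest Gevrey result known to us is due to De Anna and Kortum \cite{DK2}. For the linearized two dimensional equations, around a shear flow which is initially exactly quadratic near a critical point, they follow the growth up to times of order $k^{-1/4}$ and obtain Gevrey-$4$ data without a solution. This leaves open the range $2<s<4$ for the linearized equations. We know of no earlier theorem on local non-existence or norm inflation for the nonlinear equations.

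The purpose of this paper is to settle the whole range $s>2$, for both the linearized and the nonlinear problem. Let $d\in\{1,2\}$ be the number of tangential variables, so that $d=2$ is the three dimensional case. For a constant outer flow $U_\infty\in\R^d$, the tangential velocity $u\in\R^d$ and the normal velocity $w$ satisfy
\begin{equation}\label{prandtl}
\begin{cases}
\pd_tu+u\cdot\nabla u+w\,\pd_zu-\pd_z^2u=0,\qquad \nabla\cdot u+\pd_zw=0,\\
(u,w)|_{z=0}=0,\qquad \lim\limits_{z\to+\infty}u=U_\infty,
\end{cases}
\end{equation}
where $x\in\T^d$, $z>0$ and $\nabla=\nabla_x$. We show that every shear flow satisfying \eqref{twist} is a limit of Gevrey-$s$ data for which \eqref{prandtl} has no Gevrey-$s$ solution. No uniqueness or continuous dependence is assumed.

Our starting point is the pair of auxiliary unknowns introduced in \cite{DG,LMY} to prove well-posedness. In these unknowns the linearized system is local in $z$. On the scales $t\sim k^{-1/2}$ and $z\sim k^{-1/4}$ it reduces to a complex harmonic oscillator plus a constant matrix, whose only growing mode is that of \cite{GD}. A link between this mode and the harmonic oscillator was found earlier in \cite{DK1}. We use the reduction to prove an exponential dichotomy for the exact evolution over one short time step. The usual cone argument of hyperbolic dynamics then allows us to iterate the step of the order of $\sqrt k$ times.

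For non-existence, the difficulty is that a hypothetical solution contains higher frequencies, which could grow faster than the mode we insert. We estimate the faster components backward in time, from the assumed bound on the solution, and the slower ones forward in time. We also localize this estimate in $x$. Infinitely many perturbations can then be placed in disjoint strips, in the spirit of the constructions of Bourgain and Li \cite{BL} for the Euler equations. Norm inflation is proved by a convergent version of Grenier's expansion \cite{Gr}.

Section 2 contains the statements. The linearized problem is studied in Section 3 and the nonlinear one in Section 4. The Appendix contains the estimates on the harmonic oscillator.

\section{Main results}

Fix a weight $\varrho(z)=e^{\alpha z}$ with $\alpha>0$, or $\varrho(z)=(1+z)^\alpha$ with $\alpha>\frac12$. The spaces $L^2_\varrho=H^0_\varrho$ and $H^1_\varrho$ of functions of $z$ have the norms
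\[
|f|_0=\|\varrho f\|_{L^2(\R^+)},\qquad |f|_1=|f|_0+|f'|_0 .
\]
Note that $\|f\|_{L^1}\le C|f|_0$ and $\|f\|_{L^\infty}\le C|f|_1$. For functions of $(x,z)$ we set $\cH^m_j=H^m(\T^d;H^j_\varrho)$, with normalized measure on $\T^d$, and write $\|\cdot\|$ for the norm of $\cH^0_0$. With $\hat f(n)$ the Fourier coefficients in $x$, the Gevrey space $G^s_\beta$ has the norm
\[
\|f\|_{G^s_\beta}=\sup_{n\in\Z^d}e^{\beta|n|^{1/s}}|\hat f(n)|_1 .
\]
Our data will lie in the much smaller space
\[
\cD^s=\big\{f\in C_c^\infty(\T^d\times(0,\infty)):\ \pd_z^jf\in G^s_\beta\ \text{ for all }j\ge0,\ \beta>0\big\}.
\]
Convergence in $\cD^s$ means convergence in all these norms.

A shear flow is a classical solution $U(t,z)\in\R^d$ of
\[
\pd_tU=\pd_z^2U,\qquad U|_{z=0}=0,\qquad \lim_{z\to+\infty}U=U_\infty,\qquad U|_{t=0}=U_0 .
\]
We always assume that
\begin{equation}\label{A1}
\sup_{0\le t\le1}\big(\|U(t)\|_{W^{4,\infty}}+|U_z(t)|_1\big)<\infty ,
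\end{equation}
and all times below lie in $[0,1]$. Then $U_z$ and $U_{zz}$ are Lipschitz in $(t,z)$, $U_{zz}(t,0)=0$, and $U_0''\to0$ at infinity. For $p\in\R^d$ define
\[
\Sigma(p)=\{0\}\cup\Big\{\tfrac12|p\cdot U_0''(z)|^{1/2}:\ p\cdot U_0'(z)=0\Big\},\qquad \sigma(p)=\max\Sigma(p).
\]
For each $\gamma>0$, only finitely many critical points contribute a value $\ge\gamma$, because they are isolated and form a compact subset of $(0,\infty)$. The instability assumption is
\begin{equation}\label{A2}
\sigma:=\sigma(\xi)>0\quad\text{for some }\xi\in\Z^d .
\end{equation}

\begin{remark}
For $d=1$, \eqref{A2} says that $U_0$ has a non-degenerate critical point. For $d=2$ it follows from \eqref{twist}, as observed in \cite{LWY}. Indeed, the direction of $U_0'$ turns near $z_0$, so at some nearby point it is orthogonal to a nonzero $\xi\in\Z^2$, and there $\xi\cdot U_0''\ne0$. Condition \eqref{A1} holds for the exponentially decaying flows of \cite{LWY}. Nothing is assumed about the other critical points.
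\end{remark}

Fix such a $\xi$, a critical point $z_*$ at which $\sigma(\xi)$ is attained, and a nonzero smooth function $\phi(y)\ge0$ supported in $\{\sigma y^2\le1\}$. For large integers $k$ put
\[
\phi_k(z)=\phi\big(k^{1/4}(z-z_*)\big)\,\xi,\qquad f_k(x,z)=\cos(k\xi\cdot x)\,\phi_k(z).
\]
Writing $u=U+v$ turns \eqref{prandtl} into
\begin{equation}\label{non}
\mathcal Lv=B(v,v),\qquad v|_{z=0}=0,\qquad v|_{t=0}=v_0,
\end{equation}
where
\begin{align*}
\mathcal Lv&=\pd_tv+U\cdot\nabla v-U_z\int_0^z\nabla\cdot v-\pd_z^2v,\\
B(f,g)&=-f\cdot\nabla g+\Big(\int_0^z\nabla\cdot f\Big)\pd_zg .
\end{align*}
On each Fourier mode $e^{in\cdot x}$, the linearized equation $\mathcal Lv=0$ is a bounded perturbation of the Dirichlet heat equation in $L^2_\varrho$. Let $\cT_n(t,t')$ be its solution operator. The linear result is the following.

\begin{theorem}\label{thm_lin}
Assume \eqref{A1} and \eqref{A2}.

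i) For every $\eta\in(0,\sigma)$ there are $T_0,C>0$ such that, for all integers $k\ge C$,
\begin{align*}
\|\cT_{k\xi}(t,t')\|_{L^2_\varrho\to L^2_\varrho}&\le C\sqrt k\,e^{(\sigma+\eta)\sqrt k(t-t')},&&0\le t'\le t\le T_0,\\
\|\cT_{k\xi}(t,0)\phi_k\|_{L^2(\R^+)}&\ge C^{-1}e^{(\sigma-\eta)\sqrt k\,t}\,|\phi_k|_0,&&Ck^{-1/2}\le t\le T_0 .
\end{align*}

ii) There are $T_0>0$ and $v_0\in\bigcap_{s>2}\cD^s$ such that, for each $t\in(0,T_0]$,
\[
\|\cT_{k\xi}(t,0)\hat v_0(k\xi)\|_{L^2(\R^+)}\ge e^{\sigma\sqrt k\,t/2}\quad\text{for all large }k .
\]
In particular, the linearized problem with datum $v_0$ has no solution in $L^\infty(0,T;\cH^m_0)$ for any $T>0$ and $m\in\R$.
\end{theorem}

\begin{remark}
Let $\sigma'<\sigma|\xi|^{-1/2}$. By part i), the linearized flow from time $0$ to any fixed small $t>0$ is unbounded from $\cH_0^{m_1}$ to $\cH_0^{m_2}$ for all $m_1,m_2$, even after composition with $e^{-\sigma't|\nabla|^{1/2}}$. In \cite[Theorem 1]{LWY}, a supremum over the initial and final times is taken, and the loss $m_1-m_2$ is less than $\frac14$ except for specially chosen profiles.
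\end{remark}

For the nonlinear problem we use the following notion of solution.

\begin{define}
A solution of \eqref{non} on $[0,T]$ is a real function $v\in L^\infty(0,T;\cH^3_1)$ which vanishes at $z=0$, satisfies the equation in the sense of distributions, and has the initial value $v_0$. The equation makes $v$ continuous in time with values in $\cH^0_0$.
\end{define}

The main result of the paper is the next theorem.

\begin{theorem}\label{thm_non}
Assume \eqref{A1} and \eqref{A2}.

i) For every $s>2$ there is a sequence of data $v_0$, tending to $0$ in $\cD^s$, for each of which \eqref{non} has no solution in $L^\infty(0,T;G^s_\beta)$ for any $T>0$ and any $\beta>0$.

ii) For every integer $\ell\ge1$ there is $m_*$ with the following property. For each integer $m\ge m_*$ there is a sequence of data $v_0$, supported in a fixed compact subset of $\T^d\times(0,\infty)$ and tending to $0$ in $C^{m+\ell}$, for each of which \eqref{non} has no solution in $L^\infty(0,T;\cH^m_1)$ for any $T>0$.
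\end{theorem}

Finally, solutions which do exist can leave the shear flow arbitrarily fast.

\begin{theorem}\label{thm_inf}
Assume \eqref{A1} and \eqref{A2}, and let $v_0^k=e^{-\sqrt k/\log k}f_k$, so that $v_0^k\to0$ in $\cD^s$ for every $s>2$. There are $c,C>0$ such that, for large $k$, problem \eqref{non} with datum $v_0^k$ has a solution $v^k$ on an interval $[0,t_k]$ with $t_k\le C/\log k$, which is analytic in $x$ and satisfies
\[
\|v^k(t_k)\|_{H^m(\T^d;L^2(\R^+))}\ge c\,k^{m-7/4}\qquad\text{for all }m\ge0 .
\]
\end{theorem}

\begin{remark}
For the polynomial weight, the class excluded in Theorem \ref{thm_non} i) contains the periodic version of the spaces of index $s$ used in \cite{LMY}, where existence is proved for $1<s\le2$. Theorem \ref{thm_inf} gives norm inflation in $H^2$. With $m=0$ it also rules out H\"older dependence, with any exponent, from $G^s_\beta$ to $L^2$. This strengthens the failure of Lipschitz dependence on Sobolev data in \cite[Theorem 2]{LWY}. We do not claim that the exponent $7/4$ is optimal, or that the data of Theorem \ref{thm_non} i) have no solution of lower regularity than $G^s$.
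\end{remark}

\section{Linear instability}

In this section we prove Theorem \ref{thm_lin}, together with two propositions on which the nonlinear results rest.

\subsection{The linear instability mechanism}

For $n\in\Z^d$ let $D_n=\pd_t+in\cdot U-\pd_z^2$. The $n$-th mode of the equation $\mathcal Lv=F$ is
\begin{equation}\label{mode}
D_nv-U_z\int_0^zin\cdot v=F,\qquad v|_{z=0}=0,\qquad v|_{t=0}=v_0 .
\end{equation}
Following \cite{DG,LMY}, we compare it with the system
\begin{equation}\label{hl}
\begin{cases}
D_nh=in\cdot\lambda,\qquad D_n\lambda=2U_{zz}h+F,\\
(h_z,\lambda)|_{z=0}=0,\qquad (h,\lambda)|_{t=0}=(0,v_0),
\end{cases}
\end{equation}
for a scalar $h$ and a vector $\lambda$. If $v_0\in L^2_\varrho$ and $F\in L^\infty(0,T;L^2_\varrho)$, both problems have unique solutions in $C([0,T];L^2_\varrho)\cap L^2(0,T;H^1_\varrho)$, since they are bounded perturbations of heat equations.

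\begin{lemma}\label{lem_red}
We have $v=\lambda+U_z\int_0^zh$, and
\begin{equation}\label{hl_bound}
|h(t)|_0+|\lambda(t)|_0\le C\jp{n}^2\sup_{t'\le t}|v(t')|_0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $H=\int_0^zh$ and $\tilde v=\lambda+U_zH$. Then $\pd_zD_nH=D_nh+in\cdot U_zH=in\cdot\tilde v$, and $D_nH=-h_z=0$ at $z=0$. Hence $D_nH=\int_0^zin\cdot\tilde v$. Since $U_z$ solves the heat equation,
\[
D_n(U_zH)=U_zD_nH-2U_{zz}h .
\]
So $\tilde v$ solves \eqref{mode}, and $\tilde v=v$.

As $n\cdot U$ is real, Kato's inequality gives $(\pd_t-\pd_z^2)|H|\le|D_nH|\le C|n||v|_0$. By the maximum principle, $\|H(t)\|_{L^\infty}\le C|n|\sup_{t'\le t}|v|_0$. This bounds $\lambda=v-U_zH$, and the energy estimate for $D_nh=in\cdot\lambda$ then bounds $h$.
\end{proof}

Let $k$ be a large parameter, and write $n=kp$ and $X=(h,\Lambda)=(h,\sqrt k\lambda)$. Then \eqref{hl} takes the form
\begin{equation}\label{sys}
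\pd_tX+ik\,(p\cdot U)X-\pd_z^2X=\sqrt k\,MX+G,\qquad
M=\begin{pmatrix}0&ip^T\\2U_{zz}&0\end{pmatrix},
\end{equation}
with $G=(0,\sqrt kF)$. We study \eqref{sys} for general $p\in\R^d$, general sources and general data, always with $(h_z,\Lambda)|_{z=0}=0$. Let $S(t,t')=S_{k,p}(t,t')$ be its solution operator. By Lemma \ref{lem_red},
\begin{equation}\label{TS}
\cT_{kp}(t,t')v_0=\cV(t)S(t,t')(0,\sqrt k\,v_0),\qquad \cV(t)X:=k^{-1/2}\Lambda+U_z(t)\int_0^zh .
\end{equation}
For bounded $p$ and $G=0$, the energy estimate reads
\begin{equation}\label{energy}
|X(t)|_0^2+\int_{t'}^t|X_z|_0^2\le Ce^{C\sqrt k(t-t')}|X(t')|_0^2 .
\end{equation}

At a point $(t,z)$ we set
\[
\kappa=p\cdot U_{zz},\qquad r=\tfrac12|\kappa|^{1/2},\qquad \nu=r(1+i\operatorname{sgn}\kappa),\quad\text{so that }\nu^2=i\kappa/2 .
\]
The eigenvalues of $M$ are $\pm2\nu$, together with $0$ if $d=2$. For $\kappa\ne0$, the eigenvalue $2\nu$ has right eigenvector $(\nu,U_{zz})$ and left eigenvector $(2\nu,ip^T)$. Let $P$ be its spectral projection. For bounded $p$ and $\tau\ge0$,
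\begin{equation}\label{matrix}
|e^{\tau M}|\le C(1+\tau)^2e^{2r\tau},\qquad |P|+|e^{\tau M}-e^{2\nu\tau}P|\le C_\gamma\quad\text{if }r\ge\gamma>0 .
\end{equation}
The first bound follows by unitary triangularization, and the second from the separation of the eigenvalues.

Near a critical point of $p\cdot U$, in the variables $\tau=\sqrt k\,t$ and $y=k^{1/4}z$, the left side of \eqref{sys} is modelled on $\pd_\tau+\cA_\kappa$, where $\cA_\kappa=-\pd_y^2+i\kappa y^2/2$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem_osc}
Let $\kappa\neq0$, and let $Q_\nu$ be the rank one projection on $L^2(\R)$ with kernel $(\nu/\pi)^{1/2}e^{-\nu(y^2+y'^2)/2}$. There are absolute constants $C,\tau_0$ such that
\begin{gather*}
\|e^{-\tau\cA_\kappa}\|\le Ce^{-r\tau},\qquad \|e^{-\tau\cA_\kappa}-e^{-\nu\tau}Q_\nu\|\le Ce^{-3r\tau}\qquad(\tau\ge0),\\
\|e^{-\tau\cA_\kappa}1_{\{|y|\ge R\}}\|\le Ce^{-rR^2/8}\qquad(r\tau\ge\tau_0,\ R>0).
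\end{gather*}
\end{lemma}

Thus the matrix amplifies at the rate $2r$ and the oscillator damps at the rate $r$. Exactly one mode grows, and its rate is $r$.

\subsection{Construction of an exponential dichotomy}

Fix $p_0\in\R^d$ and $\gamma>0$ with $\gamma\notin\Sigma(p_0)$. Choose $\delta\in(0,\gamma/2)$ such that $\Sigma(p_0)$ does not meet $[\gamma-2\delta,\gamma+2\delta]$. Let $z_1,\dots,z_J$, with $J\ge0$, be the critical points of $p_0\cdot U_0$ at which $r>\gamma$.

For $t$ in a small interval $[0,T_0]$ and $p$ in a small neighborhood $\mathcal O$ of $p_0$, these points continue to critical points $z_j(t)=z_j(t,p)$ of $p\cdot U(t)$. They are Lipschitz in $t$, stay away from each other and from $0$, and satisfy $r\ge\gamma+\delta$. After shrinking $T_0$ and $\mathcal O$, there is $c>0$ such that
\begin{equation}\label{slope}
|p\cdot U_z(t,z)|\ge c\min\{1,|z-z_1(t)|,\dots,|z-z_J(t)|\}\quad\text{wherever }r\ge\gamma-2\delta .
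\end{equation}
Near the $z_j$ this follows from non-degeneracy. If it failed away from them, we could find $t_i\to0$, $p_i\to p_0$ and points at which $r\ge\gamma-2\delta$ and $p_i\cdot U_z\to0$. These points are bounded, because $U_0''\to0$ at infinity and $U_{zz}$ is Lipschitz in $t$. A limit point would be a further critical point of $p_0\cdot U_0$ with $r\ge\gamma-2\delta$, which is impossible.

Let $\nu_j(t)$ and $P_j(t)$ be the values of $\nu$ and $P$ at $(t,z_j(t))$. Define
\[
\Pi_j(t)=P_j(t)\,Q_{\nu_j(t)},
\]
where $Q$ acts in the variable $k^{1/4}(z-z_j(t))$, on functions extended by zero to $z<0$. Since $\varrho(z)/\varrho(z')\le e^{C|z-z'|}$, these operators are uniformly bounded on $L^2_\varrho$. If $L$ is fixed and $|t-t'|\le2Lk^{-1/2}$, then $k^{1/4}|z_j(t)-z_j(t')|\to0$. Therefore
\begin{equation}\label{proj}
\Pi_i(t)\Pi_j(t')=\delta_{ij}\Pi_j(t')+o(1)\quad\text{as }k\to\infty,
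\end{equation}
uniformly and in operator norm. For a function $X(t)$ we set
\[
a(t)=\sum_j|\Pi_j(t)X(t)|_0,\qquad b(t)=\Big|X(t)-\sum_j\Pi_j(t)X(t)\Big|_0 .
\]
Then $|X|_0\le a+b\le C_0|X|_0$ for a constant $C_0$.

\begin{lemma}\label{lem_step}
For every $\ve>0$ there are $L$ and $k_0$ with the following property. Let $k\ge k_0$, $p\in\mathcal O$, $0\le t'<t\le T_0$ and $\tau=\sqrt k(t-t')\in[L,2L]$. If $X(t)=S(t,t')X(t')$, then
\begin{equation}\label{step}
b(t)\le\ve e^{\gamma\tau}|X(t')|_0,\qquad a(t')\le\ve e^{-\gamma\tau}a(t)+\ve|X(t')|_0 .
\end{equation}
\end{lemma}

\begin{proof}
We choose first $L$, then a length $R\ge1$, and finally $k_0$. Constants without subscripts are independent of all three. We use the variables $y=k^{1/4}z$ and $\tau\in[0,2L]$, but take $L^2$ norms with respect to $dz$.

(1) \emph{Localization.} Put $y_0=0$ and $y_j=k^{1/4}z_j(t')$ for $1\le j\le J$. For large $k$ there are smooth real functions $\chi_i(y)$, $i\ge0$, with $\sum\chi_i^2=1$ on $[0,\infty)$ and with the following properties. Their supports are intervals of length at most $10R$, each point lies in at most two supports, $|\chi_i'|+|\chi_i''|\le C/R$, and $\chi_j=1$ on $\{|y-y_j|\le R\}$ for $0\le j\le J$. For $i>J$ pick a point $y_i\in\operatorname{supp}\chi_i$.

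A subscript $i$ will denote the value at $(t',k^{-1/4}y_i)$. On $\operatorname{supp}\chi_i$ we have $\varrho/\varrho_i=1+o(1)$, so for large $k$
\begin{equation}\label{glue}
\sum_i\varrho_i^2\|\chi_ig\|_{L^2}^2\le2|g|_0^2,\qquad \Big|\sum_i\chi_ig_i\Big|_0^2\le2\sum_i\varrho_i^2\|g_i\|_{L^2}^2 .
\end{equation}

(2) \emph{Freezing the coefficients.} The equation is $\pd_\tau X+iVX-\pd_y^2X=MX$, with $V=\sqrt k\,p\cdot U$. Since $U_z$ and $U_{zz}$ are Lipschitz, on $\operatorname{supp}\chi_i$ we have
\begin{gather*}
V(\tau,y)=V(\tau,y_i)+W_i(y)+O_{L,R}(k^{-1/4}),\qquad M=M_i+O_{L,R}(k^{-1/4}),\\
W_i(y):=k^{1/4}(p\cdot U_z)_i\,(y-y_i)+\tfrac12\kappa_i(y-y_i)^2,
\end{gather*}
and also $\pd_yV=W_i'+O_{L,R}(k^{-1/4})$. For $i\ge1$ define, on the whole line,
\[
X_i(\tau)=e^{-i\int_0^\tau V(\tau',y_i)d\tau'}\,e^{\tau M_i}\,e^{-\tau(-\pd_y^2+iW_i)}\big(\chi_iX(t')\big).
\]
Let $X_0$ solve the problem on the half line with datum $\chi_0X(t')$, with the exact potential $V$ and the original boundary conditions, but with $M$ replaced by $M_0$.

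The potentials $V$ and $W_i$ are real, so all these model evolutions have norm at most $C_L$. The function $\chi_iX$ solves the $i$-th model equation with the source $-2\chi_i'\pd_yX-\chi_i''X+O_{L,R}(k^{-1/4})\chi_iX$. By Duhamel's formula and \eqref{energy},
\begin{equation}\label{freeze}
\sum_i\varrho_i^2\|\chi_iX-X_i\|_{L^2}^2\le\big(C_LR^{-2}+C_{L,R}k^{-1/2}\big)|X(t')|_0^2 .
\end{equation}

(3) \emph{The model evolutions.} Let $\tau\in[L,2L]$ and $e_\tau=(1+\tau)^2e^{(\gamma-\delta)\tau}$. There are four cases.

If $i=0$, then $M_0$ is strictly triangular, because $U_{zz}(t',0)=0$. Energy estimates for $\Lambda$ and then for $h$ bound the evolution by $C(1+\tau)$.

If $i>J$ and $r_i\le\gamma-\delta$, we complete the square in $W_i$. By \eqref{matrix} and Lemma \ref{lem_osc}, the evolution is bounded by $C(1+\tau)^2e^{2r_i\tau}e^{-r_i\tau}\le Ce_\tau$. When $\kappa_i=0$ the scalar semigroup is a contraction, and the same bound holds.

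If $i>J$ and $r_i>\gamma-\delta$, then \eqref{slope} applies on $\operatorname{supp}\chi_i$ for large $k$. This set is at distance at least $R$ from $y_1,\dots,y_J$, so $|W_i'|\ge cR/2$ on it. Hence it is at distance at least $c'R$ from the vertex of the parabola $W_i$. If $(\gamma-\delta)L\ge\tau_0$, the last estimate of Lemma \ref{lem_osc} gives $\|X_i(\tau)\|_{L^2}\le C_Le^{-c''R^2}\|\chi_iX(t')\|_{L^2}$.

If $1\le i\le J$, then $W_i=\frac12\kappa_i(y-y_i)^2$. By \eqref{matrix} and Lemma \ref{lem_osc}, the evolution equals $c_iP_iQ_{\nu_i}+O(1)$, where $c_i$ is a scalar with
\[
e^{(\gamma+\delta)\tau}\le|c_i|=e^{r_i\tau}\le C_L .
\]
Moreover, $\chi_i\Pi_i(t')\chi_i-\Pi_i(t')\to0$ in norm as $R\to\infty$, uniformly for large $k$.

(4) \emph{Conclusion.} Write $X=\sum\chi_iX_i+\sum\chi_i(\chi_iX-X_i)$ and use \eqref{glue} and \eqref{freeze}. Taking $R$ and then $k_0$ large, we obtain
\[
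\Big|X(t)-\sum_{j=1}^Jc_j\Pi_j(t')X(t')\Big|_0\le Ce_\tau|X(t')|_0 .
\]
By \eqref{proj}, each difference $\Pi_j(t)X(t)-c_j\Pi_j(t')X(t')$ obeys the same bound. Hence
\[
b(t)\le Ce_\tau|X(t')|_0,\qquad e^{(\gamma+\delta)\tau}a(t')\le a(t)+Ce_\tau|X(t')|_0 .
\]
Since $C$ does not depend on $L$, this gives \eqref{step} if $L$ was chosen large enough.
\end{proof}

For a function on $[0,T]$ we write
\[
[Y]_\gamma=\sup_{0\le t\le T}e^{-\gamma\sqrt k\,t}|Y(t)|_0,
\]
with $\|\cdot\|$ in place of $|\cdot|_0$ if $Y$ also depends on $x$.

\begin{prop}\label{prop_dich}
Let $p_0\in\R^d$ and $0<\gamma\notin\Sigma(p_0)$. There are $C,T_0>0$ and a neighborhood $\mathcal O$ of $p_0$ such that, for $k\ge C$, $p\in\mathcal O$ and $T\le T_0$, every solution of \eqref{sys} satisfies
\begin{equation}\label{dich}
[X]_\gamma\le C\Big(|X(0)|_0+e^{-\gamma\sqrt k\,T}|X(T)|_0+k^{-1/2}[G]_\gamma\Big).
\end{equation}
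If $\gamma>\sigma(p_0)$, the term containing $X(T)$ can be omitted, and
\begin{equation}\label{upper}
\|S(t,t')\|_{L^2_\varrho\to L^2_\varrho}\le Ce^{\gamma\sqrt k(t-t')},\qquad0\le t'\le t\le T_0 .
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem_step} with $\ve=1/(2C_0+4)$. If $\sqrt k\,T<L$, then \eqref{energy} suffices. Otherwise choose $0=t_0<\dots<t_N=T$ with $\sqrt k(t_{i+1}-t_i)\in[L,2L]$. Let $a_i$, $b_i$ and $x_i$ be the values of $a$, $b$ and $|X|_0$ at $t_i$, multiplied by $e^{-\gamma\sqrt k\,t_i}$. Put $\bar x=\max x_i$ and $g=k^{-1/2}[G]_\gamma$. By Duhamel's formula, \eqref{energy} and \eqref{step},
\[
b_{i+1}\le\ve\bar x+Cg,\qquad a_i\le\ve(C_0+1)\bar x+Cg\qquad(0\le i<N).
\]
Also $b_0\le C_0x_0$ and $a_N\le C_0x_N$. Thus $\bar x\le\frac12\bar x+C(x_0+x_N+g)$. Intermediate times are covered by \eqref{energy}, and \eqref{dich} follows.

If $\gamma>\sigma(p_0)$, then $J=0$ and $a\equiv0$, so $x_N$ does not appear. Starting the same argument at time $t'$ gives \eqref{upper}.
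\end{proof}

\subsection{Construction of growing solutions}

We now take $p=\xi$ and define
\[
\Phi_k(t)=S_{k,\xi}(t,0)(0,\sqrt k\,\phi_k).
\]
Note that $|\Phi_k(0)|_0$ is comparable to $k^{3/8}$.

\begin{prop}\label{prop_grow}
For $0<\gamma<\sigma$ there are $C,T_0>0$ such that, for $k\ge C$ and $Ck^{-1/2}\le t\le T_0$,
\begin{equation}\label{lower}
|\Phi_k(t')|_0\le Ce^{-\gamma\sqrt k(t-t')}|\Phi_k(t)|_0\qquad(0\le t'\le t),
\end{equation}
and
\begin{equation}\label{visible}
\|\cV(t)Y\|_{L^2(\R^+)}\ge\frac{|\Phi_k(t)|_0}{C\sqrt k}\qquad\text{whenever }|Y-\Phi_k(t)|_0\le C^{-1}|\Phi_k(t)|_0 .
\end{equation}
\end{prop}

\begin{proof}
Increasing $\gamma$, we may assume $\gamma\notin\Sigma(\xi)$. Use the notation of the previous subsection with $p_0=\xi$, $X=\Phi_k$ and $z_1=z_*$. The left eigenvector $(2\nu_1,i\xi^T)$ does not annihilate $(0,\xi)$, and $\operatorname{Re}\int\phi\,e^{-\nu_1(0)y^2/2}dy>0$ by the choice of $\phi$. Hence $|\Phi_k(0)|_0\le C_*a(0)$, with $C_*\ge2$ independent of $k$.

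Apply Lemma \ref{lem_step} with $\ve\le1/(2C_*)$. If $|\Phi_k(t')|_0\le C_*a(t')$ at the start of a step, then \eqref{step} gives
\[
a(t')\le2\ve e^{-\gamma\tau}a(t),\qquad b(t)\le2\ve^2C_*a(t)\le\ve a(t).
\]
In particular $|\Phi_k(t)|_0\le2a(t)$, and the argument can be repeated. Any interval $[0,t]$ with $Lk^{-1/2}\le t\le T_0$ can be divided into admissible steps. This proves \eqref{lower} when $t'$ is a division point, and \eqref{energy} gives it for the other $t'$. It also shows that $b(t)\le\ve a(t)$.

To prove \eqref{visible}, let $Y=(h,\Lambda)$ satisfy $|Y-\Phi_k(t)|_0\le\ve|\Phi_k(t)|_0$. Choose $j$ with $|\Pi_j(t)\Phi_k(t)|_0\ge a(t)/J$. Put $y=k^{1/4}(z-z_j(t))$, and evaluate $\nu$, $\kappa$ and $U_{zz}$ at $(t,z_j(t))$. Then
\[
\Pi_j(t)\Phi_k(t)=\zeta\,(\nu,U_{zz})e^{-\nu y^2/2},
\]
where $k^{-1/8}|\zeta|$ is comparable to $a(t)$. The other Gaussians are negligible on $|y|\le1$. So for large $k$,
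\[
Y=\zeta\big[(\nu,U_{zz})e^{-\nu y^2/2}+O(\ve)\big]\quad\text{in }L^2(-1,1;dy),
\]
with constants independent of $\ve$. Let $l(y)=k^{1/4}\xi\cdot U_z(t,z)=\kappa y+O(k^{-1/4})$. For some number $\zeta'$ we have, in the same space,
\[
\sqrt k\,\xi\cdot\cV(t)Y=\xi\cdot\Lambda+l(y)\Big(\zeta'+\int_0^yh\,dy'\Big)=\zeta\big[\kappa g(y)+O(\ve)\big]+\zeta'l(y),
\]
where
\[
g(y)=e^{-\nu y^2/2}+\nu y\int_0^ye^{-\nu y'^2/2}dy' .
\]
The function $g$ is even, $g(0)=1$, and $\nu$ stays in a compact set away from $0$. Since $l$ is close to the odd function $\kappa y$, the distance in $L^2(-1,1)$ from $\kappa g$ to the line $\mathbb Cl$ is bounded below. If $\ve$ was chosen small enough, it follows that $\sqrt k\|\cV(t)Y\|_{L^2}\ge ck^{-1/8}|\zeta|\ge c'|\Phi_k(t)|_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_lin}}

The operators $\cV(t)$ are uniformly bounded on $L^2_\varrho$. So the upper bound in i) follows from \eqref{TS} and \eqref{upper}. The lower bound follows from \eqref{TS}, from \eqref{visible} with $Y=\Phi_k(t)$, and from \eqref{lower} with $t'=0$.

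For ii), take $v_0=\sum_{k\ge k_0}e^{-\sqrt k/\log k}f_k$ with $k_0$ large. This function belongs to $\cD^s$ for all $s>2$, and $\hat v_0(k\xi)=\frac12e^{-\sqrt k/\log k}\phi_k$. Part i) with $\eta=\sigma/4$ gives the stated growth. The Fourier coefficients of a solution are $\cT_n(t,0)\hat v_0(n)$, so no solution lies in $L^\infty(0,T;\cH^m_0)$. \qed

\section{Nonlinear instability}

In this section we prove Theorems \ref{thm_non} and \ref{thm_inf}. We use two elementary estimates. At each point $x$,
\begin{equation}\label{bil}
|B(f,g)|_0\le C\big(|f|_1|\nabla g|_0+|\nabla f|_0|g|_1\big).
\end{equation}
If $\pd_tg-\pd_z^2g=f$ and $g|_{z=0}=0$, the explicit heat kernel gives
\begin{equation}\label{heat}
|g(t)|_1\le C|g(0)|_1+C\int_0^t(t-t')^{-1/2}|f(t')|_0\,dt' .
\end{equation}

\subsection{Estimates localized in the tangential variable}

Let $v$ be a solution of \eqref{non} on $[0,T]$ and put $F=B(v,v)$. Define $(h,\lambda)$ by solving \eqref{hl} for each Fourier mode, so that $v=\lambda+U_z\int_0^zh$. Unless stated otherwise, constants may depend on the assumed bound for $v$ and on the intervals $I,I'$ below, but not on $v$ itself.

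\begin{lemma}\label{lem_flat}
Let $N\ge1$ and let $v$ be bounded in $L^\infty(0,T;\cH^{N+2}_1)$. Then, for every $x$,
\begin{align}
|v(t,x)|_1&\le C|v_0(x)|_1+C\sup_{t'\le t}|\nabla v(t',x)|_0,\label{smooth}\\
|v(t,x)|_1&\le C_N\sum_{j\le N}|\nabla^jv_0(x)|_1+C_Nt^{N/2}.\label{flat}
\end{align}
\end{lemma}

\begin{proof}
Let $m_j(t)=\sum_{i\le j}\sup_{t'\le t}|\nabla^iv(t',x)|_1$. By the Sobolev embedding, $m_N\le C_N$. Regard \eqref{non} as a heat equation in $(t,z)$, with $x$ a parameter. By \eqref{bil} its source is bounded by $C|\nabla v|_0$, so \eqref{heat} gives \eqref{smooth}. Differentiating in $x$, we get in the same way $m_j(t)\le C_Nm_j(0)+C_N\sqrt t\,m_{j+1}(t)$ for $j<N$. Iteration gives \eqref{flat}.
\end{proof}

Let $I'\Subset I$ be open intervals of $\T$. For $x_*\in I'$ and an integer $\mu\ge2$, define
\[
\omega(x)=\Big(\frac{2+\cos(x_1-x_*)}3\Big)^\mu .
\]
This is a trigonometric polynomial of degree $\mu$ with $\sum_n|\hat\omega(n)|=1$. At $x_1=x_*$ we have $\omega=1$ and $\nabla\omega=0$. Every derivative of $2+\cos$ is bounded in modulus by $2+\cos$. Using the Leibniz rule for the first inequality, we get
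\begin{equation}\label{omega}
|\pd_1^j\omega|\le\mu^j\omega\quad(j\ge0),\qquad\hat\omega(0)\ge c/\mu,\qquad\omega\le e^{-c\mu}\quad\text{for }x_1\notin I .
\end{equation}
Let $P_{>K}$ be the projection on the frequencies $|n|>K$, and set
\[
\Theta(K)=\sup_{t\le T}\|\jp{\nabla}^3P_{>K/2}(h,\lambda)(t)\| .
\]
Multiplication by $\omega$ shifts frequencies by at most $\mu$. Hence, for $K\ge2\mu$ and $g\in\{h,\lambda,v\}$,
\begin{equation}\label{tail}
\|\jp{\nabla}^3P_{>K}(\omega g)\|\le C\Theta(K),\qquad\|\omega\nabla g\|\le2K\|\omega g\|+C\Theta(K).
\end{equation}
By \eqref{bil} and \eqref{omega}, with $C_\varrho$ depending only on the weight $\varrho$,
\begin{equation}\label{force}
\|\omega F\|\le C_\varrho\sup_{x_1\in I}|v|_1\,\|\omega\nabla v\|+Ce^{-c\mu}.
\end{equation}

\begin{lemma}\label{lem_loc}
Let $K\ge\mu^2$, and suppose that $|v(t,x)|_1\le K^{-1}$ for $x_1\in I$ and $t\le T$. Then, uniformly in $x_*\in I'$,
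\[
\|\jp{\nabla}^3(\omega v)(t)\|\le CK^4e^{C_1\sqrt K\,t}\big(\|\omega v_0\|+\Theta(K)+e^{-c\mu}\big),
\]
where $C_1$ depends only on $U$ and $\varrho$.
\end{lemma}

\begin{proof}
With $D=\pd_t+U\cdot\nabla-\pd_z^2$ we have $Dh=\nabla\cdot\lambda$ and $D\lambda=2U_{zz}h+F$. Let $E^2=\|\omega h\|^2+K\|\omega\lambda\|^2$, and let $C'$ denote constants depending only on $U$ and $\varrho$. Then $\|\omega v\|\le C'E$. The energy estimate and \eqref{omega} give
\[
\frac{dE}{dt}\le C'(\mu+\sqrt K)E+C'\|\omega\nabla\lambda\|+\sqrt K\|\omega F\| .
\]
By \eqref{tail} and \eqref{force}, the right side is at most $C_1\sqrt KE+C\sqrt K(\Theta(K)+e^{-c\mu})$. We conclude by Gronwall's inequality, since $E(0)=\sqrt K\|\omega v_0\|$ and $\|\jp{\nabla}^3(\omega v)\|\le CK^3E+C\Theta(K)$.
\end{proof}

We shall compare $v$ with the growing linear solution. Given $k>2\mu$ and an amplitude $\ep>0$, set
\[
X=(h,\sqrt k\lambda),\qquad X_L=\ep\operatorname{Re}\big(e^{ik\xi\cdot x}\Phi_k\big),\qquad Z=X-X_L .
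\]
The Fourier coefficient of $\omega X_L$ at $k\xi$ is $\frac12\hat\omega(0)\ep\Phi_k$. That of $\omega X$ involves only frequencies of $X$ larger than $k/2$. Therefore
\begin{equation}\label{clash}
c\mu^{-1}\ep|\Phi_k(t)|_0\le|\widehat{\omega Z}(t,k\xi)|_0+C\sqrt k\,\Theta(k).
\end{equation}
Both parts of Theorem \ref{thm_non} will be proved by contradicting this inequality. The next lemma shows that the dichotomy survives multiplication by $\omega$.

\begin{lemma}\label{lem_dich}
Let $n\in\Z^d$, and suppose that \eqref{dich} holds for $p=n/k$ and some $\gamma>0$. If $\mu/\sqrt k$ is small enough in terms of $U$ and the constant in \eqref{dich}, then
\[
[\widehat{\omega Z}(n)]_\gamma\le C\Big(\|\omega Z(0)\|+e^{-\gamma\sqrt k\,T}\|\omega Z(T)\|+[\omega F]_\gamma\Big).
\]
The term at time $T$ can be omitted if it can be omitted in \eqref{dich}.
\end{lemma}

\begin{proof}
Call the bracket on the right $\Gamma$. Write $Z=(Z^0,Z')$ with $Z'=(Z^1,\dots,Z^d)$. Then
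\[
DZ=\big(k^{-1/2}\nabla\cdot Z',\ 2\sqrt k\,U_{zz}Z^0+\sqrt kF\big).
\]
Let $Y_j$ and $F_j$ be the $n$-th Fourier coefficients of $(\pd_1^j\omega)Z$ and $(\pd_1^j\omega)F$. Then $Y_j$ solves \eqref{sys} with
\[
G=(0,\sqrt kF_j)+U^1Y_{j+1}-(k^{-1/2}Y^1_{j+1},0),
\]
where $U^1$ is the first component of $U$. By \eqref{dich} and \eqref{omega},
\[
[Y_j]_\gamma\le C\mu^j\Gamma+Ck^{-1/2}[Y_{j+1}]_\gamma .
\]
The number $\bar y=\sup_j\mu^{-j}[Y_j]_\gamma$ is at most $[\omega Z]_\gamma$, hence finite. It satisfies $\bar y\le C\Gamma+C\mu k^{-1/2}\bar y$, and the last term can be absorbed.
\end{proof}

\subsection{Proof of Theorem \ref{thm_non}(i)}

The main step is the following statement, in which the datum is prescribed only on a strip.

\begin{prop}\label{prop_no}
Let $s>2$ and $A\ge1$, and let $I\subset\T$ be an open interval. For all sufficiently large $k$, problem \eqref{non} has no solution on $[0,1/A]$ such that
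\[
\|v\|_{L^\infty(0,1/A;G^s_{1/A})}\le A\qquad\text{and}\qquad v_0=e^{-Ak^{1/s}}f_k\quad\text{for }x_1\in I .
\]
\end{prop}

\begin{proof}
Suppose that $v$ is such a solution. Fix $I'\Subset I$ and put
\[
q=k^{1/s},\quad\ep=e^{-Aq},\quad T=\frac{Aq}{\sigma\sqrt k},\quad\mu=\lfloor k^{\frac14+\frac1{2s}}\rfloor,\quad\beta=\frac1{3A}.
\]
Because $s>2$, the time $T$ tends to zero like a power of $k$, and $q\ll\mu\ll\sqrt k$. By \eqref{hl_bound}, the Fourier coefficients of $(h,\lambda)$ are bounded by $Ce^{-2\beta|n|^{1/s}}$. Hence
\begin{equation}\label{theta}
\Theta(K)\le Ce^{-\beta K^{1/s}}.
\end{equation}

(1) \emph{The solution is exponentially small on a smaller strip.} By \eqref{flat} with $N$ large, $|v|_1\le k^{-1}$ for $x_1\in I$ and $t\le T$. Using $s>2$ again, choose $\theta\in(0,1)$ so small that
\[
C_1A\sigma^{-1}\theta^{1/2}\le\tfrac12\beta\theta^{1/s}.
\]
We have $\|\omega v_0\|\le C(\ep+e^{-c\mu})$. Lemma \ref{lem_loc} with $K=\theta k$ therefore gives
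\[
\|\jp{\nabla}^3(\omega v)(t)\|\le Ck^4e^{-\beta\theta^{1/s}q/2}\qquad(t\le T).
\]
At $x_1=x_*$ we have $\nabla v=\nabla(\omega v)$. By the Sobolev embedding, $|\nabla v|_0$ obeys the same bound there. The point $x_*\in I'$ is arbitrary. So \eqref{smooth} yields, with $\delta=\beta\theta^{1/s}/3$ and $k$ large,
\begin{equation}\label{small}
|v(t,x)|_1\le e^{-\delta q}\qquad\text{for }x_1\in I',\ t\le T .
\end{equation}

(2) \emph{The solution follows the linear one.} From now on $x_*$ is the midpoint of $I'$, so that \eqref{force} also holds with $I'$ in place of $I$. Set
\[
\vartheta=\frac\beta{2A},\qquad\eta=\frac{\delta\vartheta}6,\qquad\gamma_1=\frac{\sigma(A+\delta)}A,\qquad\gamma_2=\frac{\sigma(A+\delta+\eta)}A .
\]
Then $\gamma_1\sqrt k\,T=(A+\delta)q$ and $(\gamma_2-\gamma_1)\sqrt k\,T=\eta q$. Let $t_*=(1-\vartheta)T$. By \eqref{upper} and \eqref{lower}, with rates close enough to $\sigma$, we have for large $k$
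\begin{equation}\label{XL}
\ep|\Phi_k(t)|_0\le e^{(\eta-A)q+\sigma\sqrt k\,t}\quad(t\le T),\qquad\ep|\Phi_k(t_*)|_0\ge e^{-(A\vartheta+\eta)q}.
\end{equation}
Since $Z(0)=0$ for $x_1\in I$, and $\|X\|\le C\sqrt k$, it follows that
\[
\|\omega Z(0)\|\le C\sqrt k\,e^{-c\mu},\qquad\|\omega Z(T)\|\le Ce^{\eta q}.
\]

We now estimate the finite quantity $\mathcal N=[\omega Z]_{\gamma_1}$. Take $K=\rho k$, where the constant $\rho>|\xi|+1$ satisfies $\beta\rho^{1/s}\ge A+\delta$. The function $\omega X_L$ has no frequency above $K$. So by \eqref{tail} and \eqref{theta},
\[
[P_{>K}(\omega Z)]_{\gamma_1}\le C\sqrt k\,e^{-(A+\delta)q}.
\]
For each $p_0$, the set $\Sigma(p_0)\cap[\gamma_1,\gamma_2]$ is finite, so Proposition \ref{prop_dich} applies with some $\gamma\in[\gamma_1,\gamma_2]$. Cover the ball $\{|p|\le\rho\}$ by finitely many of the resulting neighborhoods. Then \eqref{dich} holds for every $p=n/k$ with $|n|\le K$, with a uniform constant and a rate $\gamma(n)\in[\gamma_1,\gamma_2]$. For such a rate,
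\[
e^{-\eta q}[Y]_{\gamma_1}\le[Y]_{\gamma(n)}\le[Y]_{\gamma_1}.
\]
Apply Lemma \ref{lem_dich} to each of these $O(k^2)$ frequencies and sum the squares. Together with the bound for the high frequencies, this gives
\[
\mathcal N\le Cke^{\eta q}\Big(e^{(\eta-A-\delta)q}+[\omega F]_{\gamma_1}\Big).
\]
On the other hand, $\|\omega v\|\le C\|\omega Z\|+C\|X_L\|$. By \eqref{force}, \eqref{tail}, \eqref{small} and \eqref{XL},
\[
[\omega F]_{\gamma_1}\le Cke^{-\delta q}\big(\mathcal N+e^{(\eta-A)q}\big).
\]
Since $\eta<\delta$, the term containing $\mathcal N$ can be absorbed. For large $k$ we obtain $\mathcal N\le e^{(3\eta-A-\delta)q}$.

(3) \emph{Contradiction.} At time $t_*$ the last bound gives
\[
\|\omega Z(t_*)\|\le e^{(3\eta-(A+\delta)\vartheta)q}=e^{-(A\vartheta+3\eta)q}.
\]
Insert this, \eqref{theta} and \eqref{XL} in \eqref{clash}. As $\beta=2A\vartheta$, we find
\[
c\mu^{-1}e^{-(A\vartheta+\eta)q}\le e^{-(A\vartheta+3\eta)q}+C\sqrt k\,e^{-2A\vartheta q}.
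\]
This is false for large $k$, because $0<\eta<A\vartheta$. None of the thresholds on $k$ depends on $v$.
\end{proof}

We now construct the data. Choose real functions $\psi_j(x_1)$, $j\ge1$, of Gevrey class $2$, with pairwise disjoint supports, such that $\psi_j=1$ on an open interval $I_j$. We have $|\hat\psi_j(n)|\le C_je^{-c_j|n|^{1/2}}$, and $|n|^{1/s}$ is subadditive. Hence
\[
\|\pd_z^i(\psi_jf_k)\|_{G^s_\beta}\le C_{i,j,\beta}\,k^{(i+1)/4}e^{\beta|k\xi|^{1/s}}.
\]
Put $\beta_j=j/(2|\xi|^{1/s})$. Choose $k_j$ so large that Proposition \ref{prop_no} applies with $A=j$ and $I=I_j$, and that $g_j=e^{-jk_j^{1/s}}\psi_jf_{k_j}$ satisfies
\[
\|\pd_z^ig_j\|_{G^s_{\beta_j}}\le2^{-j}\qquad(0\le i\le j).
\]
The functions $v_0=\sum_{j\ge j_0}g_j$ belong to $\cD^s$ and tend to $0$ there as $j_0\to\infty$.

Suppose that one of them had a solution $v\in L^\infty(0,T;G^s_\beta)$. Take $j\ge j_0$ larger than $1/T$, $1/\beta$ and the norm of $v$. Since $v_0=e^{-jk_j^{1/s}}f_{k_j}$ for $x_1\in I_j$, this contradicts Proposition \ref{prop_no}. \qed

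\subsection{Proof of Theorem \ref{thm_non}(ii)}

Let $m\ge10$, $N=\lfloor m/2\rfloor$ and $\ep=k^{-m-\ell-1}$. We claim that the following holds if $m$ is large in terms of $U$, $\varrho$, $\xi$ and $\ell$. Given $A\ge1$ and an open interval $I$, for all large $k$ there is no solution on $[0,1/A]$ which is bounded by $A$ in $\cH^m_1$ and has $v_0=\ep f_k$ for $x_1\in I$.

Suppose that $v$ is such a solution. Put
\[
\mu=\lfloor k^{1/4}\rfloor,\qquad T=\frac{2(\ell+8)\log k}{\sigma\sqrt k}.
\]
By \eqref{hl_bound}, $\Theta(k)\le Ck^{6-m}$. By \eqref{flat}, for $x_1\in I$, $t\le T$ and large $k$,
\[
|v|_1\le C(\ep k^{N+1}+T^{N/2})\le k^{-N/5}\le k^{-1}.
\]
Lemma \ref{lem_loc} with $K=k$ and \eqref{tail} give $\|\omega\nabla v\|\le Ck^{C_2-m}$, where the exponent $C_2$ depends only on $C_1$, $\sigma$ and $\ell$. By \eqref{force}, $\|\omega F\|\le Ck^{C_2-m-N/5}$.

Apply Lemma \ref{lem_dich} with $n=k\xi$ and $\gamma=2\sigma$. There is no term at time $T$, and $\|\omega Z(0)\|\le C\sqrt k\,e^{-c\mu}$. So
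\[
|\widehat{\omega Z}(T,k\xi)|_0\le Ck^{4(\ell+8)+C_2-m-N/5}\le Ck^{-m},
\]
provided that $N/5\ge4(\ell+8)+C_2$. This condition defines $m_*$. The right side of \eqref{clash} at time $T$ is then at most $Ck^{13/2-m}$. By \eqref{lower} with $\gamma=\sigma/2$, its left side is at least $c\,\ep k^{\ell+8}=ck^{7-m}$. This contradiction proves the claim.

With $\psi_j$ as above, $\|k^{-m-\ell-1}\psi_jf_k\|_{C^{m+\ell}}\le C_j/k$. Choose $k_j$ so large that this is at most $2^{-j}$, and that the claim holds with $A=j$ and $I=I_j$. As in part i), the data $\sum_{j\ge j_0}k_j^{-m-\ell-1}\psi_jf_{k_j}$ have the required properties. \qed

\subsection{Proof of Theorem \ref{thm_inf}}

(1) \emph{Growth of the harmonics.} There are $C,T_0>0$ such that, for large $k$ and all integers $l\ge2$ and $|j|\le l$,
\begin{equation}\label{harm}
\|S_{k,j\xi}(t,t')\|_{L^2_\varrho\to L^2_\varrho}\le Ce^{\frac34l\sigma\sqrt k(t-t')},\qquad0\le t'\le t\le T_0 .
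\end{equation}
Indeed, the energy estimate for \eqref{sys} in the norm $(|h|_0^2+4|\xi|^2\sigma^{-2}|\Lambda|_0^2)^{1/2}$ gives the rate $(\frac12|j|\sigma+C)\sqrt k$. This proves \eqref{harm} for $l$ larger than some $l_0$. The finitely many remaining cases follow from \eqref{upper}, because $\sigma(j\xi)=|j|^{1/2}\sigma\le l\sigma/\sqrt2<\frac34l\sigma$.

(2) \emph{The expansion.} Let $\ep=e^{-\sqrt k/\log k}$ and $\gamma=\frac78\sigma$, and decrease $T_0$ so that Proposition \ref{prop_grow} applies. The continuous increasing function
\[
E(t)=\ep\sup_{t'\le t}e^{\gamma\sqrt k(t-t')}|\Phi_k(t')|_0
\]
satisfies $E(t')\le e^{-\gamma\sqrt k(t-t')}E(t)$ for $t'\le t$.

Let $v_1$ solve $\mathcal Lv_1=0$ with datum $\ep f_k$, and put $F_1=0$. For $l\ge2$ let $v_l$ solve
\[
\mathcal Lv_l=F_l:=\sum_{i=1}^{l-1}B(v_i,v_{l-i})
\]
with zero initial and boundary data. Let $X_l=(h_l,\sqrt k\lambda_l)$ be the corresponding solutions of \eqref{hl}. They contain only the frequencies $jk\xi$ with $|j|\le l$. We use the norms $\|g\|_{(i)}=\sum_n|\hat g(n)|_i$, $i=0,1$, in which \eqref{bil} remains valid.

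Suppose that $l\ge2$ and $\|F_l(t)\|_{(0)}\le c_lE(t)^l$ on $[0,T_0]$. By \eqref{harm},
\begin{equation}\label{Xl}
\|X_l(t)\|_{(0)}\le C\sqrt k\,c_lE(t)^l\int_0^te^{-\frac18l\sigma\sqrt k(t-t')}dt'\le\frac Cl\,c_lE(t)^l .
\end{equation}
The source in the equation $(\pd_t-\pd_z^2)\lambda_l=-U\cdot\nabla\lambda_l+2U_{zz}h_l+F_l$ is therefore bounded by $C\sqrt k\,c_lE^l$. By \eqref{heat}, $\|\lambda_l\|_{(1)}\le Ck^{1/4}c_lE^l$. Since $v_l=\lambda_l+U_z\int_0^zh_l$, we obtain
\begin{equation}\label{vl}
\|v_l\|_{(1)}\le Ck^{1/4}c_lE^l,\qquad\|\nabla v_l\|_{(0)}\le Ck\,c_lE^l,
\end{equation}
with $C$ independent of $k$ and $l$. The same bounds hold for $l=1$ with $c_1=1$, because $\|X_1\|_{(0)}\le E$ and $\ep|\phi_k|_1\le CE(0)$.

By \eqref{bil} and induction, we can thus take $c_l=C_3k^{5/4}\sum_{i=1}^{l-1}c_ic_{l-i}$ for a constant $C_3$. This is the recursion of the Catalan numbers, so
\[
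c_l\le(4C_3k^{5/4})^{l-1}.
\]

(3) \emph{The time of inflation.} Fix a small $\theta\in(0,\frac12)$, and define $t_k$ by
\[
4C_3k^{5/4}E(t_k)=\theta .
\]
We have $c\,\ep e^{\gamma\sqrt k\,t}\le E(t)\le C\ep\sqrt k\,e^{C\sqrt k\,t}$. Hence $t_k$ exists for large $k$, $t_k\le C/\log k$, and $\sqrt k\,t_k\to\infty$.

On $[0,t_k]$ we have $c_lE^l\le\theta^{l-1}E$. By \eqref{vl}, the series $v^k=\sum_lv_l$ converges geometrically. Since $v_l$ has frequencies at most $lk|\xi|$, the sum is analytic in $x$, and it solves \eqref{non}.

By \eqref{lower}, $E(t_k)\le C\ep|\Phi_k(t_k)|_0$. So by \eqref{Xl}, the Fourier coefficient of $\sum_lX_l(t_k)$ at $k\xi$ has the form $\frac\ep2Y$, with $|Y-\Phi_k(t_k)|_0\le C\theta|\Phi_k(t_k)|_0$. If $\theta$ is small enough, \eqref{visible} gives
\[
\|\widehat{v^k}(t_k,k\xi)\|_{L^2(\R^+)}\ge ck^{-1/2}E(t_k)=c'k^{-7/4}.
\]
This proves Theorem \ref{thm_inf}. \qed

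\section{Appendix}

\begin{proof}[\bf Proof of Lemma \ref{lem_osc}]
We have $\cA_\kappa=-\pd_y^2+\nu^2y^2$. The change of variables $(\tau,y)\mapsto(r\tau,\sqrt r\,y)$ reduces the lemma to the case $r=1$, that is, $\nu=1\pm i$. The semigroup is a contraction. For $\tau>0$ its kernel is given by Mehler's formula, which holds for these complex values of $\nu$ (see \cite{Ho,Bo}):
\[
K_\tau(y,y')=\Big(\frac\nu\pi\Big)^{1/2}\frac{e^{-\nu\tau}}{(1-e^{-4\nu\tau})^{1/2}}
\exp\Big(-\frac\nu4\big[(y+y')^2\tanh\nu\tau+(y-y')^2\coth\nu\tau\big]\Big).
\]
Both $\tanh\nu\tau$ and $\coth\nu\tau$ equal $1+O(e^{-2\tau})$ as $\tau\to\infty$. Hence there is $\tau_0$ such that, for $\tau\ge\tau_0$,
\begin{align*}
|K_\tau(y,y')|&\le Ce^{-\tau}e^{-(y^2+y'^2)/4},\\
\big|K_\tau(y,y')-e^{-\nu\tau}(\nu/\pi)^{1/2}e^{-\nu(y^2+y'^2)/2}\big|&\le Ce^{-3\tau}e^{-(y^2+y'^2)/4}.
\end{align*}
Taking Hilbert--Schmidt norms gives all three estimates for $\tau\ge\tau_0$. For $\tau\le\tau_0$, the first two follow from the contraction property and the boundedness of $Q_\nu$.
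\end{proof}

\end{document}
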